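\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Xc}{\mathcal X}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The Arveson--Douglas conjecture]{Endpoint Schatten class properties of
quotient modules and the Arveson--Douglas conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a graded submodule of $\C[z_1,\ldots,z_d]^r$ such that the quotient has
dimension $k$. We prove that the cross commutators of the coordinate multipliers
on the corresponding quotient of the Drury--Arveson space lie in the weak Schatten
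class $\Lc_{k,\infty}$. This is the Arveson--Douglas conjecture in a sharp endpoint
form. For radical ideals we also find the asymptotics of the singular values. In
weighted Bergman spaces the inclusion holds for all polynomial submodules, graded
or not. The proofs combine a Double Operator Integral representation with a
division theorem that comes from the compactness of the Quot scheme.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and motivations}

The subject of this paper is the commutators
$$
[B_i^*,B_j]\qquad\text{in}\ \Hc_s^r\ominus\Nc_s\,,
$$
where $B_1,\ldots,B_d$ are the compressions of the coordinate multipliers. Here
$\Hc_s$, $s>0$, is the Hilbert space of holomorphic functions on the unit ball
$\B\subset\C^d$ with reproducing kernel $(1-\langle z,w\rangle)^{-s}$. The values
$s=1$, $s=d$ and $s>d$ give the Drury--Arveson space, the Hardy space and the
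weighted Bergman spaces.

The subspace $\Nc_s$ is attached to a submodule $N$ of $\Pc^r$, where
$\Pc=\C[z_1,\ldots,z_d]$. It consists of those $f\in\Hc_s^r$ that are finite linear
combinations of elements of $N$ with coefficients holomorphic in $\B$. By Cartan's
theorems it is closed. If $N$ is \emph{graded}, that is, spanned by homogeneous
vector polynomials, then $\Nc_s$ is the closure of $N$, as one sees by taking
homogeneous components. If $N$ is a radical ideal, then $\Nc_s$ consists of the
functions that vanish on the zeros of $N$ in $\B$.

Let $S_j$ be multiplication by $z_j$ on $\Hc_s^r$, let $P$ be the orthogonal
projection onto $\Nc_s$, and put $Q=1-P$ and $B_j=QS_jQ$. Let $Z\subset\C^d$ be the
zero set of the annihilator of $\Pc^r/N$ and put
$$
k:=\dim_\C(Z\cap\B)\,.
$$
We assume throughout that $k\geq1$, since otherwise $Q$ has finite rank.

Arveson \cite{Ar1,Ar2} conjectured that, for graded $N$ and $s=1$, the commutators
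$[B_i^*,B_j]$ and $[(S_iP)^*,S_jP]$ belong to the Schatten class $\Lc_p$ for all
$p>d$. Douglas \cite{Do} conjectured that $p>k$ suffices for the first of these,
and raised the same question in the Bergman space for ideals that need not be
homogeneous. The interest of these statements is that they attach a finitely
summable $K$-homology class to a variety with arbitrary singularities.

We prove these conjectures at the critical exponent. Endpoint results also appear in the work of
Frank, Sukochev and Zanin \cite{FSZ} on $[(-\Delta)^{\epsilon/2},M_f]$. They write
this commutator as a Double Operator Integral (DOI) applied to a commutator with a
first order differential operator, and estimate the latter in a weak Schatten class
by Cwikel's inequality. The resulting a priori bound then lets them obtain spectral
asymptotics without smoothness assumptions. These steps have analogues here, with
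$P$ in the role of the function of the Laplacian, and Theorem \ref{general} (ii) uses
the same Lipschitz DOI estimate as their work.

\subsection{Main results}

The notation for trace ideals is recalled in Section \ref{sec:prelim}. Our first
theorem concerns graded modules. For its second part, let $N$ be a homogeneous
radical ideal. Let $Y$ be the union of the $(k-1)$-dimensional components of its
projective variety, and let $\sigma$ be the Fubini--Study volume on $Y$, normalized
to have mass one. If a unit vector $w$ is a regular point of $Z$, we write $\pi_w$
for the orthogonal projection onto $T_wZ\ominus\C w$.

\begin{thm}\label{graded}
Let $d,r\geq1$, let $s>0$ and let $N\subset\Pc^r$ be a graded submodule.
\begin{enumerate}[{\rm (i)}]
\item On homogeneous polynomials of degree $n$ the norm of $[P,S_j]$ is at most
$C(n+1)^{-1/2}$. Moreover, for all $i$ and $j$,
\begin{equation}\label{eq:main}
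[P,S_j]\in\Lc_{2k,\infty},\qquad [B_i^*,B_j]\in\Lc_{k,\infty},\qquad
[(S_iP)^*,S_jP]\in\Lc_{d,\infty}\,.
\end{equation}
\item If $r=1$ and $N$ is radical, then for every $v\in\C^d$ the operator
$B_v=\sum_j\bar v_jB_j$ satisfies
$$
\lim_{t\to\infty}t^{\frac1k}\mu\big(t,[B_v^*,B_v]\big)
=\Big(\frac{\deg Y}{k!}\int_Y|\pi_wv|^{2k}\,d\sigma(w)\Big)^{\frac1k}.
$$
\item If $k\geq2$, then $\sum_j[B_j^*,B_j]\notin(\Lc_{k,\infty})_0$.
\end{enumerate}
\end{thm}

Since $\Lc_{k,\infty}\subset\Lc_p$ for $p>k$, part (i) contains the conjecture of
Arveson and its refinement by Douglas. Our second theorem dispenses with the grading.

\begin{thm}\label{general}
Let $d,r\geq1$ and let $N\subset\Pc^r$ be any submodule.
\begin{enumerate}[{\rm (i)}]
\item If $s>d$, then $\Nc_s$ is the closure of $N$ and \eqref{eq:main} holds.
\item Let $s>d$ and regard $Q$ as an orthogonal projection in the weighted
$L_2$-space that contains $\Hc_s^r$. Then, for every Lipschitz function $f$ on $\B$,
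$$
\big\|[Q,M_f]\big\|_{2k,\infty}\leq C\,\|\nabla f\|_\infty\,.
$$
\item If $d-1<s\leq d$, then $[B_i^*,B_j]\in\Lc_p$ for all $p>k/(s-d+1)$. In the
Hardy space this is the range $p>k$.
\end{enumerate}
\end{thm}

No assumption is made on the singularities of $Z$ or on the way it meets the sphere.

\subsection{Comparison with known results}

\subsubsection*{Graded modules}
Arveson \cite{Ar2} treated modules generated by monomials. Guo and Wang \cite{GW}
proved Arveson's conjecture for $d\leq3$, for principal ideals and for $k\leq1$.
Kennedy and Shalit \cite{KS} treated certain reducible varieties, among them unions
of subspaces. Engli\v s and Eschmeier \cite{EE} obtained the range $p>k$ for
varieties that are smooth away from the origin. To our knowledge the general case
was open for every $d\geq4$.

\subsubsection*{Modules without grading}
Principal ideals were treated by Douglas and Wang \cite{DW} in the Bergman space and
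by Fang and Xia \cite{FX} in the Hardy space. For varieties that are smooth near the
sphere and transversal to it, see Douglas, Tang and Yu \cite{DTY} and Wang and Xia
\cite{WX1,WX2}. Theorem \ref{general} removes both conditions for algebraic
varieties. It does not cover ungraded modules when $s\leq d-1$, and for ungraded
modules with $s\leq d$ we do not claim that $\Nc_s$ is the closure of $N$.

\subsubsection*{Stable division}
Shalit \cite{Sh} observed that the conjecture follows from a norm estimate for
division by generators. The work closest to ours is that of Y.~Wang \cite{Wa}. He
allowed infinitely many generators of bounded degree, showed that an asymptotic
division property implies essential normality, and verified that property under
smoothness and transversality assumptions. Our Theorem \ref{division} is an estimate
of this type which holds for every polynomial module.

\subsection{Outline of the paper}

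In Section \ref{sec:generalproof} we construct a positive operator $D$ with
$P=\chi_{(0,\infty)}(D)$ and express $[P,S_j]$ as a DOI applied to $[S_j^*,D]$. The
latter commutator is controlled by the action of a vector field on polynomials of
bounded degree. The DOI is bounded because $D$ has a spectral gap above zero.

The gap is the main difficulty. To obtain it we give up fixed generators. We divide
by the whole space of elements of $N$ of degree at most $m$, with a norm that depends
on the point of $\B$ and is adapted to the Bergman metric. After rescaling, all the
local division problems belong to one compact Quot scheme, and so they can be solved
with a common constant. This is done in Section \ref{sec:local}, using Douady's
principle that privileged polydiscs are stable in flat families \cite{Dou}. In
Section \ref{sec:global} we patch the local solutions. This step follows the pattern
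of H\"ormander's proof of the fundamental principle \cite[Section 7.6]{Ho}, but our
norms avoid the polynomial loss that occurs there. Theorem \ref{graded} is proved in
Sections \ref{sec:gradedproof} and \ref{sec:asymp}.

\section{Preliminaries}\label{sec:prelim}

Constants $C$ and $c$ may depend on $d$, $r$, $s$ and $N$. We write $\Pc_{\leq n}$
for the polynomials of degree at most $n$ and $N_{\leq n}=N\cap\Pc_{\leq n}^r$.

\subsection{Trace ideals and Double Operator Integrals}

For a compact operator $A$ let $\mu(t,A)$ be its distance in operator norm from the
operators of rank at most $t$. The ideal $\Lc_{p,\infty}$ is defined by the condition
$\|A\|_{p,\infty}:=\sup_t t^{1/p}\mu(t,A)<\infty$, and $(\Lc_{p,\infty})_0$ by
$t^{1/p}\mu(t,A)\to0$. A product of two elements of $\Lc_{2p,\infty}$ lies in
$\Lc_{p,\infty}$.

If $\mathbf A$ is a commuting tuple of self-adjoint operators with joint spectral
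measure $E$ and $\phi$ is a bounded Borel function, then
$T^{\mathbf A}_\phi(X)=\iint\phi(x,y)\,dE(x)\,X\,dE(y)$ is defined for $X\in\Lc_2$.
When $\phi(x,y)=\phi_1(x)\phi_2(y)$ it equals
$\phi_1(\mathbf A)X\phi_2(\mathbf A)$, and this defines it for all bounded $X$.

\begin{thm}\label{lipdoi}
Let $\mathbf A=(A_1,\ldots,A_n)$, let $f$ be Lipschitz on $\mathbb R^n$ and put
$\psi_l(x,y)=(f(x)-f(y))(x_l-y_l)|x-y|^{-2}$ for $x\neq y$ and $\psi_l(x,x)=0$. For
$1<p<\infty$ the operator $T^{\mathbf A}_{\psi_l}$ is bounded on $\Lc_p$ and on
$\Lc_{p,\infty}$, with norm at most $c_{n,p}\|\nabla f\|_\infty$.
\end{thm}

For $\Lc_p$ see \cite{KPSS} and \cite[Corollary 5.2]{CSZ}. The statement for
$\Lc_{p,\infty}$ follows by interpolation.

\subsection{The spaces $\Hc_s$}

The monomials are orthogonal in $\Hc_s$, with
$\|z^\beta\|_s^2=\beta!/(s)_{|\beta|}$, where $(s)_n=s(s+1)\cdots(s+n-1)$. Let
$R=\sum_jz_j\partial_j$. One checks on monomials that
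\begin{equation}\label{eq:adjoint}
S_j^*=(R+s)^{-1}\partial_j,\qquad
[S_i^*,S_j]=(R+s)^{-\frac12}(\delta_{ij}-S_jS_i^*)(R+s)^{-\frac12},
\end{equation}
and that $\|f\|_{s+1}=\sqrt s\,\|(R+s)^{-1/2}f\|_s$. Since $QS_jP=0$, we have
$X_j:=[P,S_j]=PS_jQ$ and
\begin{equation}\label{eq:algebra}
[B_i^*,B_j]=Q[S_i^*,S_j]Q-X_i^*X_j,\qquad
[(S_iP)^*,S_jP]=P[S_i^*,S_j]P+X_jX_i^*\,.
\end{equation}
The next lemma is our substitute for Cwikel's inequality.

\begin{lem}\label{cwikel}
For $\theta>0$ we have $Q(R+s)^{-\theta}\in\Lc_{k/\theta,\infty}$. If
$\theta\leq\frac12$ and each $X_j^*$ is the product of $Q(R+s)^{-\theta}$ and a
bounded operator, then $[B_i^*,B_j]\in\Lc_{k/(2\theta),\infty}$. If this holds with
$\theta=\frac12$, then \eqref{eq:main} holds.
\end{lem}

\begin{proof}
Let $N'$ be the intersection of those primary components of $N$ whose support meets
$\B$. The product $J$ of the annihilators associated with the other components has
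no zeros in $\B$, so $1$ is a combination of elements of $J$ with holomorphic
coefficients. Since $JN'\subset N$, we get $N'\subset\Nc_s$. The module $\Pc^r/N'$
has dimension $k$. By Hilbert's theorem, $N'_{\leq n}$ therefore has codimension
$O(n^k)$ in $\Pc^r_{\leq n}$.

If $E_n$ is the projection onto $\Pc^r_{\leq n}$, it follows that $QE_n$ has rank
$O(n^k)$, while $\|(1-E_n)(R+s)^{-\theta}\|\leq n^{-\theta}$. This proves the first
assertion. The others follow from \eqref{eq:adjoint}, \eqref{eq:algebra} and
$(R+s)^{-1}\in\Lc_{d,\infty}$.
\end{proof}

\subsection{Geometry of the ball}

Put $\varrho(w)=1-|w|^2$ and let $d\lambda$ be $\varrho^{-d-1}$ times Lebesgue
measure. For $s>d$, $\Hc_s$ is the subspace of holomorphic functions in
$L_2(\nu_s)$, where $d\nu_s=c_s\varrho^s\,d\lambda$. We shall use
$$
|v|_w^2=\frac{|v|^2}{\varrho(w)}+\frac{|\langle v,w\rangle|^2}{\varrho(w)^2},\qquad
\Lambda(z,w)=1+|z-w|_w,\qquad E(w,t)=\{z:|z-w|_w<t\}.
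$$
Let $L_w$ be the linear map that equals $\varrho(w)$ on $\C w$ and
$\varrho(w)^{1/2}$ on $w^\perp$, and put $\tau_w(u)=w+L_wu$. Then $|L_wu|_w=|u|$ and
\begin{equation}\label{eq:rescale}
\frac{\varrho(\tau_wu)}{\varrho(w)}=1-2\operatorname{Re}\langle u,w\rangle
-\frac{|L_wu|^2}{\varrho(w)},\qquad |L_wu|^2\leq\varrho(w)|u|^2.
\end{equation}

\begin{lem}\label{geometry}
Let $z,w\in\B$ and $\Lambda=\Lambda(z,w)$.
\begin{enumerate}[{\rm (i)}]
\item $\Lambda/3\leq|1-\langle z,w\rangle|/\varrho(w)\leq\Lambda$.
\item $|v|_w\leq C\Lambda^2|v|_z$ for all $v\in\C^d$.
\item $E(w,\frac14)\subset\B$. For $z\in E(w,\frac14)$ the numbers $\varrho(z)$ and
$\varrho(w)$ are uniformly comparable, and so are the norms $|\cdot|_z$ and
$|\cdot|_w$.
\item If $s>d$ and $\kappa\geq s$, the operator
$$
(I_\kappa h)(z)=\int_\B|z-w|_w^{1-2d}\,\Lambda(z,w)^{2d-1-\kappa}\,h(w)\,d\lambda(w)
$$
is bounded on $L_2(\nu_s)$. Its kernel is at least $\Lambda^{-\kappa}$.
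\end{enumerate}
\end{lem}

\begin{proof}
The upper bound in (i) follows from
$1-\langle z,w\rangle=\varrho(w)-\langle z-w,w\rangle$. The lower bound follows from
$|1-\langle z,w\rangle|\geq\varrho(w)/2$ and the identity
$$
|1-\langle z,w\rangle|^2=\varrho(w)^2|z-w|_w^2+\varrho(z)\varrho(w).
$$
Next, $\varrho(z)\leq2|1-\langle z,w\rangle|\leq2\Lambda\varrho(w)$ and
$|z-w|\leq\Lambda\varrho(w)^{1/2}$. Together with
$|\langle v,w\rangle|\leq|\langle v,z\rangle|+|v||z-w|$, this gives (ii). Part (iii)
follows from \eqref{eq:rescale} and the last inequality with $z$ and $w$ interchanged.

In (iv), the part of the kernel where $|z-w|_w<\frac14$ is handled by (iii) and
Schur's test. By (i), the remaining part is at most
$C\varrho(w)^\kappa|1-\langle z,w\rangle|^{-\kappa}$. By the Forelli--Rudin theorem
\cite[Theorem 2.10]{Zh} this kernel defines a bounded operator when
$0<s-d<2(\kappa-d)$.
\end{proof}

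\section{Uniform local division}\label{sec:local}

\subsection{A compact family of resolutions}

For $m\geq1$ and $l\geq0$ let $W_l=\Pc^r_{\leq m}\otimes(\Pc_{\leq1})^{\otimes l}$,
and let $W_{-1}=\C^r$. We fix a Hilbert norm $\|\cdot\|$ on each of these spaces and
view the elements of $W_l$ as functions $q(\zeta^0,\ldots,\zeta^l)$ of $l+1$ points
of $\C^d$. For $z\in\C^d$ let
$$
\delta(z):W_l\to W_{l-1},\qquad
\delta(z)q=q(\zeta^0,\ldots,\zeta^{l-1},z),
$$
be evaluation of the last variable. For a $W_l$-valued function $u$ we write
$(\delta u)(z)=\delta(z)u(z)$. Given a subspace $V\subset W_0$, put $V_{-1}=\C^r$,
$V_0=V$ and
$$
V_{l+1}=\{q\in V_l\otimes\Pc_{\leq1}:\ \delta(z)\delta(z)q=0\ \text{for all}\ z\}.
$$
Thus $V_{l+1}$ is the space of linear syzygies of $V_l$, and we obtain a complex
\begin{equation}\label{eq:complex}
\cdots\xrightarrow{\delta}\Pc\otimes V_1\xrightarrow{\delta}\Pc\otimes V_0
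\xrightarrow{\delta}\Pc^r.
\end{equation}
An invertible affine map $\tau$ of $\C^d$ acts on $W_l$ by substitution in every
variable. We have $(\tau^*V)_l=\tau^*(V_l)$ and
$\delta(u)\tau^*=\tau^*\delta(\tau u)$.

We need the following standard results. For (a) and (b), which are due to Mumford
and Grothendieck, see \cite{Ni}. For (c) see \cite[Chapter 4]{Ei}.

\begin{fact}\label{quot}
Given $d$, $r$ and a polynomial $\Phi$, there is an $m\geq1$ with the following
properties. Let $\mathcal F$ range over the coherent subsheaves of
$\mathcal O^r_{\mathbb P^d}$ with Hilbert polynomial $\Phi$.
\begin{enumerate}[{\rm (a)}]
\item Every $\mathcal F$ is $m$-regular. In particular,
$\dim H^0(\mathcal F(n))=\Phi(n)$ for $n\geq m$.
\item The subspaces $H^0(\mathcal F(m))$ form a closed subset of the Grassmannian of
$H^0(\mathcal O(m))^r$.
\item The graded module $\bigoplus_{n\geq m}H^0(\mathcal F(n))$ is generated in
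degree $m$, and all differentials in its minimal free resolution are matrices of
linear forms.
\end{enumerate}
\end{fact}

\begin{lem}\label{family}
There are an $m\geq1$ and a compact set $\Xc$ of subspaces of $\Pc^r_{\leq m}$ such
that:
\begin{enumerate}[{\rm (i)}]
\item $N_{\leq m}$ generates $N$, and $\tau^*N_{\leq m}\in\Xc$ for every invertible
affine map $\tau$;
\item for every $V\in\Xc$ the complex \eqref{eq:complex} is exact at
$\Pc\otimes V_l$ for all $l\geq0$;
\item $V_l$ depends continuously on $V\in\Xc$.
\end{enumerate}
\end{lem}

\begin{proof}
Homogenize $N$ with a new variable $z_0$. The result is a graded submodule of
$\C[z_0,\ldots,z_d]^r$ whose part of degree $n$ is identified with $N_{\leq n}$ by
setting $z_0=1$. It is saturated, because $z_0$ is not a zero divisor on the
quotient. Hence the associated sheaf $\mathcal F_N$ satisfies
$H^0(\mathcal F_N(n))=N_{\leq n}$. Apply Fact \ref{quot} to its Hilbert polynomial
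and let $\Xc$ be the set in (b). Affine maps extend to automorphisms of
$\mathbb P^d$, so they preserve $\Xc$. Together with (c) this gives (i).

By (c), each module of syzygies in the minimal resolution is generated by its linear
elements. Hence \eqref{eq:complex} is obtained from that resolution by setting
$z_0=1$. This operation is exact on graded modules, which gives (ii).

The Betti numbers of a linear resolution are determined by the Hilbert function, so
by (a) the dimension of $V_l$ is the same for all $V\in\Xc$. If $V^n\to V$, then by
induction on $l$ every limit point of $(V^n)_l$ is contained in $V_l$, and therefore
equals $V_l$. This proves (iii).
\end{proof}

From now on $m$ and $\Xc$ are fixed.

\subsection{Division with a uniform constant}

Fix positive numbers $\theta_1,\ldots,\theta_d$ that are linearly independent over
$\mathbb Q$. For $t>0$ let $\mathcal A_t$ be the Banach algebra of power series with
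norm $\|u\|=\sum_\beta|u_\beta|t^{\theta\cdot\beta}$. The next lemma is a form of the
division theorem of Grauert and Hironaka. We include its short proof.

\begin{lem}\label{grauert}
Let $\Delta$ be a $b\times a$ matrix of polynomials and let $t$ be sufficiently
small. There is a $C$ such that every $u\in\mathcal A_t^b\cap\Delta\,\C[[z]]^a$ can
be written as $u=\Delta v$ with $v\in\mathcal A_t^a$ and $\|v\|\leq C\|u\|$.
\end{lem}

\begin{proof}
Give the monomial $z^\beta e_i$ the weight $\theta\cdot\beta+\theta_i'$, where the
$\theta_i'$ are chosen so that distinct monomials have distinct weights. We use the
equivalent $\ell_1$-norm on $\mathcal A_t^b$ in which a monomial of weight $\omega$
has norm $t^\omega$. The initial monomial of a series is its monomial of least
weight.

By Dickson's lemma there are finitely many $g_j=\Delta c_j$ such that the initial
monomial of every nonzero element of $\Delta\,\C[[z]]^a$ is divisible by the initial
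monomial $m_j$ of some $g_j$. After truncating, we may assume that the $c_j$ are
polynomial. We normalize $m_j$ to have coefficient one in $g_j$. For small $t$ we
then have $\|g_j-m_j\|\leq\frac12\|m_j\|$.

Any $u\in\mathcal A_t^b$ can be split as $\sum_ja_jm_j+u'$, where no monomial of $u'$
is divisible by an $m_j$ and $\sum_j\|a_j\|\|m_j\|+\|u'\|=\|u\|$. Replacing $m_j$ by
$g_j$ creates an error of norm at most $\frac12\|u\|$. By iteration,
$u=\sum_ja_jg_j+u'$ with $u'$ of the same kind and
$\sum_j\|a_j\|\|m_j\|\leq2\|u\|$. If $u\in\Delta\,\C[[z]]^a$, then $u'$ lies in this
module too, so $u'=0$. Take $v=\sum_ja_jc_j$.
\end{proof}

\begin{lem}\label{perturb}
Let $\alpha:F_1\to F_0$ and $\beta:F_0\to F_{-1}$ be bounded operators between Banach
spaces. Suppose that every $y\in F_0$ can be written as
\begin{equation}\label{eq:split}
y=\alpha x+y',\qquad\|x\|\leq C\|y\|,\qquad\|y'\|\leq C\|\beta y\|.
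\end{equation}
If $\|\alpha'-\alpha\|$ and $\|\beta'-\beta\|$ are at most $1/(4C)$ and
$\beta'\alpha'=0$, then \eqref{eq:split} holds for $\alpha',\beta'$ with the constant
$4C$.
\end{lem}

\begin{proof}
With $x$ as in \eqref{eq:split}, the vector $y_1=y-\alpha'x$ satisfies
$\beta'y_1=\beta'y$ and $\|y_1\|\leq C\|\beta'y\|+\frac12\|y\|$. So
$\|y_1\|\leq\frac34\|y\|$ whenever $\|y\|>4C\|\beta'y\|$. Repeat this step until the
norm is at most $4C\|\beta'y\|$. If that never happens, the iterates tend to zero.
In either case the norms of the successive vectors $x$ add up to at most $4C\|y\|$.
\end{proof}

\begin{prop}\label{local}
There are $\epsilon\in(0,1)$ and $C$ such that the following holds for all $V\in\Xc$
and $0\leq l\leq d$. Let $u:\B\to V_{l-1}$ be bounded and holomorphic. If $l\geq1$,
assume that $\delta u=0$. If $l=0$, assume that $u=\delta\tilde v$ for some
holomorphic $\tilde v:\B\to V_0$. Then there is a holomorphic
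$v:\epsilon\B\to V_l$ with
$$
\delta v=u\quad\text{on}\ \epsilon\B,\qquad
\sup_{\epsilon\B}\|v\|\leq C\sup_\B\|u\|.
$$
\end{prop}

\begin{proof}
By compactness it suffices to treat all $V$ in a neighbourhood of a given
$V^0\in\Xc$. Choose $t$ so small that Lemma \ref{grauert} applies to the
differentials $\Pc\otimes V^0_l\to\Pc\otimes V^0_{l-1}$, $0\leq l\leq d$, and that
the closed polydisc with radii $2t^{\theta_i}$ lies in $\B$.

We claim that \eqref{eq:split} holds with $\alpha=\beta=\delta$ on
$\mathcal A_t\otimes V^0_l$ for $0\leq l<d$. Given $y$, Lemma \ref{grauert} provides
$y'$ with $\delta y'=\delta y$ and $\|y'\|\leq C\|\delta y\|$. Since $\C[[z]]$ is
flat over $\Pc$, the complex \eqref{eq:complex} stays exact over $\C[[z]]$. Thus
$y-y'$ is the image of a formal power series, and a second application of
Lemma \ref{grauert} provides $x$.

For $V$ near $V^0$, orthogonal projection identifies $V_l^0$ with $V_l$, by
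Lemma \ref{family} (iii). The differentials of $V$ then become polynomial matrices
of degree at most $m$ whose coefficients are close to those for $V^0$. Hence they are
close in operator norm over $\mathcal A_t$. By Lemma \ref{perturb},
\eqref{eq:split} holds for all these $V$ with one constant.

By Cauchy's estimates, the norm of $u$ over $\mathcal A_t$ is at most
$C\sup_\B\|u\|$. If $l\geq1$, apply \eqref{eq:split} to $y=u$. Then $y'=0$ and we
take $v=x$. If $l=0$, apply it to $y=\tilde v$ and take $v=y'$. Finally, the norm of
$\mathcal A_t$ dominates the supremum on a ball $\epsilon\B$.
\end{proof}

\section{Global division}\label{sec:global}

In this section $s>d$, and $V_l$ denotes the spaces associated with $V=N_{\leq m}$.
For $w\in\B$ and $q\in W_l$ we put
$$
\|q\|_w:=\|\tau_w^*q\|.
$$
By Lemma \ref{geometry} (ii), the affine map $\tau_w^{-1}\tau_z$ has coefficients of
size at most $C\Lambda(z,w)^2$. Therefore, for $l\leq d$,
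\begin{equation}\label{eq:temperate}
\|q\|_z\leq C\Lambda(z,w)^{2(m+d)}\|q\|_w,\qquad
\|\delta(z)q\|_z\leq C\|q\|_z\,.
\end{equation}
We measure differential forms at $z$ by the norm dual to $|\cdot|_z$. Let
$\Kc_l^j$ be the Hilbert space of $V_l$-valued $(0,j)$-forms $\gamma$ on $\B$ with
$$
\|\gamma\|^2=\int_\B\|\gamma(z)\|_z^2\,d\nu_s(z)<\infty.
$$
Then $\delta:\Kc_l^j\to\Kc_{l-1}^j$ is bounded and commutes with $\db$. Our goal in
this section is the following result.

\begin{thm}\label{division}
For every $f\in\Nc_s$ there is a holomorphic $g:\B\to N_{\leq m}$ such that
$$
f(z)=\big(g(z)\big)(z)\quad\text{for all}\ z\in\B,\qquad
\int_\B\|g(z)\|_z^2\,d\nu_s(z)\leq C\|f\|_s^2\,.
$$
\end{thm}

\subsection{The $\db$-equation}

Put $\Omega_{ij}=-\partial_i\db_j\log\varrho$, so that
$|v|_w^2=\sum\Omega_{ij}(w)v_i\bar v_j$, and
$$
\Omega=\sum_{i,j}\Omega_{ij}(w)\,dw_i\wedge d\bar w_j,\qquad
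b=\sum_{i,j}\Omega_{ij}(w)(\bar w_j-\bar z_j)\,dw_i\,.
$$
We use the weighted Koppelman formula of Berndtsson and Andersson \cite{BA}, with the
section $b$ and the standard weight for the ball.

\begin{fact}\label{koppelman}
For every $\kappa\in\mathbb N$ there are constants $c_0,\ldots,c_{d-1}$ with the
following property. Let
$$
K(z,w)=\sum_{i=0}^{d-1}c_i
\Big(\frac{\varrho(w)}{1-\langle z,w\rangle}\Big)^{\kappa+i}\,
\frac{b\wedge(\db b)^{d-1-i}\wedge\Omega^i}{|z-w|_w^{2(d-i)}},
$$
where $\db$ acts in both variables, and let
$H\gamma(z)=\pm\int_\B K(z,w)\wedge\gamma(w)$, with a sign that depends on the degree
of $\gamma$. Then $\gamma=\db H\gamma+H\db\gamma$ for every smooth, compactly
supported $(0,j)$-form $\gamma$ on $\B$ with $j\geq1$.
\end{fact}

\begin{lem}\label{dbar}
If $\kappa$ is large enough, then $H:\Kc_l^j\to\Kc_l^{j-1}$ is bounded for
$0\leq l\leq d$ and $j\geq1$. If $\gamma\in\Kc_l^j$ and $\db\gamma=0$ in the sense of
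distributions, then $\db H\gamma=\gamma$.
\end{lem}

\begin{proof}
Fix $w$ and first measure the differentials of both variables by the norm dual to
$|\cdot|_w$. In the coordinates given by $\tau_w$ this is the Euclidean norm, and by
\eqref{eq:rescale} the derivatives of $\log\varrho$ of order two and three at the
origin are bounded independently of $w$. Hence
$$
|\Omega|\leq C,\qquad|b|\leq C|z-w|_w,\qquad|\db b|\leq C\Lambda.
$$
By Lemma \ref{geometry} (i) we get $|K|\leq C|z-w|_w^{1-2d}\Lambda^{3d-\kappa}$.
Measuring the differentials $d\bar z_i$ at $z$ instead of $w$ costs a factor
$C\Lambda^{2d}$, by Lemma \ref{geometry} (ii). A $(d,d)$-form of unit norm at $w$ is
a constant multiple of $d\lambda(w)$.

The kernel is scalar, so $H$ preserves the class of $V_l$-valued forms. With
\eqref{eq:temperate} we obtain
$$
\|H\gamma(z)\|_z\leq C\int_\B|z-w|_w^{1-2d}\,\Lambda(z,w)^{7d+2m-\kappa}\,
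\|\gamma(w)\|_w\,d\lambda(w).
$$
Boundedness now follows from Lemma \ref{geometry} (iv).

By mollification, Fact \ref{koppelman} extends to compactly supported $\gamma$ with
$\gamma$ and $\db\gamma$ in $L_2$. Let $\db\gamma=0$ and put
$\vartheta_n=\vartheta(n\varrho)$, where $\vartheta$ is smooth, vanishes on $[0,1]$
and equals one on $[2,\infty)$. By \eqref{eq:rescale} the forms $\db\vartheta_n$ are
uniformly bounded. Hence $\vartheta_n\gamma\to\gamma$ and
$\db\vartheta_n\wedge\gamma\to0$ in norm, and we may pass to the limit in
$\vartheta_n\gamma=\db H(\vartheta_n\gamma)+H(\db\vartheta_n\wedge\gamma)$.
\end{proof}

\subsection{Proof of Theorem \ref{division}}

Let $a\in\B$ and $0<t\leq\frac18$. We apply Proposition \ref{local} to
$\tau^*N_{\leq m}\in\Xc$ with $\tau(u)=\tau_a(tu)$. This shows that its conclusion
holds for the spaces $V_l$ with
\begin{equation}\label{eq:transfer}
E(a,t),\ E(a,\epsilon t),\ \|\cdot\|_a\qquad\text{in place of}\qquad
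\B,\ \epsilon\B,\ \|\cdot\|,
\end{equation}
and with a constant that depends on $t$ but not on $a$.

\emph{Step 1: local solutions.} By Lemma \ref{geometry} (iii) there is a $c_*\geq1$
such that $|\cdot|_a\leq c_*|\cdot|_{a'}$ whenever $E(a,\frac14)$ meets
$E(a',\frac14)$. Put
$$
t_0=\frac\epsilon8,\qquad t_l=\frac{\epsilon\,t_{l-1}}{2c_*},\qquad
\eta=\frac{t_d}{4c_*}\,.
$$
Choose a set $\Gamma\subset\B$ that is maximal among sets separated by a sufficiently
small fixed Bergman distance. Then the ellipsoids $E(a,\frac14)$, $a\in\Gamma$, have
bounded overlap, and there is a smooth partition of unity $(\chi_a)_{a\in\Gamma}$
with $\operatorname{supp}\chi_a\subset E(a,\eta)$ and $\db\chi_a$ uniformly bounded.
Put $F(a)=\sup_{E(a,1/8)}|f|$. By the mean value inequality and the bounded overlap,
\begin{equation}\label{eq:meanvalue}
\sum_{a\in\Gamma}F(a)^2\varrho(a)^s\leq C\|f\|_s^2\,.
\end{equation}

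Call $\mathbf a=(a_0,\ldots,a_l)\in\Gamma^{l+1}$ admissible if the supports of the
$\chi_{a_i}$ have a common point. Let $\mathbf a^i$ be the tuple with $a_i$ omitted.
For admissible $\mathbf a$ and $l\leq d$ we construct holomorphic functions
$g_{\mathbf a}:E(a_0,t_l)\to V_l$ such that
\begin{equation}\label{eq:cech}
\delta g_{\mathbf a}=
\begin{cases}f&\text{if}\ l=0,\\[2pt]
\sum_{i=0}^l(-1)^ig_{\mathbf a^i}&\text{if}\ l\geq1,\end{cases}
\qquad\sup_z\|g_{\mathbf a}(z)\|_{a_0}\leq C\max_iF(a_i).
\end{equation}
For $l=0$ use \eqref{eq:transfer} with $t=\frac18$. Its hypothesis holds because
$f\in\Nc_s$ and $N_{\leq m}$ generates $N$.

Let $l\geq1$. By the choice of $\eta$, the set $E(a_0,t_{l-1}/(2c_*))$ is contained
in $E(a_i,t_{l-1})$ for every $i$. On this set the sum
$\sum_i(-1)^ig_{\mathbf a^i}$ is therefore defined. It is annihilated by $\delta$,
since the terms given by \eqref{eq:cech} for $l-1$ cancel in pairs. It is bounded by
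$C\max_iF(a_i)$, since the norms $\|\cdot\|_{a_i}$ are comparable by
\eqref{eq:temperate}. So \eqref{eq:transfer} with $t=t_{l-1}/(2c_*)$ yields
$g_{\mathbf a}$.

\emph{Step 2: differential forms.} For $0\leq l\leq d$ put
$$
\gamma_l=\sum_{\mathbf a=(a_0,\ldots,a_l)}g_{\mathbf a}\,\chi_{a_0}\,
\db\chi_{a_1}\wedge\cdots\wedge\db\chi_{a_l},
$$
the sum being over admissible tuples. By \eqref{eq:meanvalue} and \eqref{eq:cech},
$\gamma_l\in\Kc_l^l$ and $\|\gamma_l\|\leq C\|f\|_s$. Moreover,
$$
\delta\gamma_0=f,\qquad\delta\gamma_{l+1}=\db\gamma_l\quad(0\leq l<d).
$$
To see the second identity, insert \eqref{eq:cech} into $\delta\gamma_{l+1}$. The
terms with $i\geq1$ vanish because $\sum_a\db\chi_a=0$. The term with $i=0$ equals
$\db\gamma_l$ because $\sum_a\chi_a=1$.

\emph{Step 3: correction.} Define $\omega_l\in\Kc_l^l$ by descending induction:
$$
\omega_d=\gamma_d,\qquad\omega_l=\gamma_l-\delta H\omega_{l+1}.
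$$
Then $\|\omega_l\|\leq C\|f\|_s$, and $\delta\omega_l=\delta\gamma_l$ since
$\delta^2=0$. The form $\omega_d$ is $\db$-closed for reasons of degree. If
$\omega_{l+1}$ is closed, then Lemma \ref{dbar} gives
$$
\db\omega_l=\delta\gamma_{l+1}-\delta\omega_{l+1}=0.
$$
Hence $g=\omega_0$ is holomorphic, $\delta g=f$ and $\|g\|\leq C\|f\|_s$. \qed

\section{Proof of Theorem \ref{general}}\label{sec:generalproof}

Until the proof of part (iii) we assume $s>d$. Let $\Kc=\Kc_0^0$, fix a large integer
$\kappa$ and define, for $g\in\Kc$,
$$
(Ug)(z)=\int_\B\frac{\big(g(w)\big)(z)}{(1-\langle z,w\rangle)^\kappa}\,
d\nu_\kappa(w),\qquad D=UU^*.
$$
For $q\in\Pc^r_{\leq m}$ and $v\in\C^d$, the substitution $z=\tau_w(u)$ shows that
\begin{equation}\label{eq:growth}
|q(z)|\leq C\Lambda(z,w)^m\|q\|_w,\qquad
|\partial_vq(z)|\leq C\Lambda(z,w)^{m-1}|v|_w\|q\|_w,
\end{equation}
where $\partial_v=\sum_jv_j\partial_j$. By Lemma \ref{geometry} (i) and (iv),
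$U:\Kc\to\Hc_s^r$ is therefore bounded.

\begin{lem}\label{gap}
The space $\Nc_s$ is the closure of $N$, and $cP\leq D\leq CP$ for some $c>0$. In
particular, $P=\chi_{(0,\infty)}(D)$.
\end{lem}

\begin{proof}
For fixed $w$, the function $(1-\langle z,w\rangle)^{-\kappa}$ is a uniform limit of
polynomials on $\B$. Hence $Ug$ lies in the closure of $N$ when $g$ has compact
support, and by density for all $g\in\Kc$.

Given $f\in\Nc_s$, let $g$ be as in Theorem \ref{division}. By \eqref{eq:temperate},
the coefficients of $g$ in a fixed basis of $N_{\leq m}$ are bounded by
$C\varrho(w)^{-2(m+d)}\|g(w)\|_w$. For large $\kappa$ they are thus holomorphic
functions in $L_2(\nu_\kappa)$, and the reproducing formula gives $Ug=f$. So the
range of $U$ is $\Nc_s$, and this is the closure of $N$. Finally,
$|\langle h,f\rangle|=|\langle U^*h,g\rangle|\leq C\|U^*h\|\|f\|_s$ for all
$h\in\Hc_s^r$, which means that $\|Ph\|_s\leq C\|U^*h\|$.
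\end{proof}

The next lemma reduces matters to a commutator with a vector field.

\begin{lem}\label{simple}
There are bounded operators $G_j:\Kc\to\Hc_s^r$ such that
$$
S_j^*U-UM_{\bar w_j}=(R+s)^{-\frac12}G_j\,.
$$
\end{lem}

\begin{proof}
By density we may assume that $g\in\Kc$ has compact support. Put
$e=S_j^*Ug-U(\bar w_jg)$. By \eqref{eq:adjoint},
$$
(R+s)e=\int_\B\big(\partial_j-\bar w_jR-s\bar w_j\big)
\frac{\big(g(w)\big)(z)}{(1-\langle z,w\rangle)^\kappa}\,d\nu_\kappa(w),
$$
where the derivatives act in $z$. The vector field $\partial_j-\bar w_jR$ multiplies
$(1-\langle z,w\rangle)^{-\kappa}$ by $\kappa\bar w_j$. Its commutator with
multiplication by $q=g(w)$ is multiplication by $\partial_vq$, where
$v=e_j-\bar w_jz$. Since $|v|\leq2$ and
$\langle v,w\rangle=\bar w_j(1-\langle z,w\rangle)$, we have
$$
|v|_w\leq2\varrho(w)^{-\frac12}+\Lambda(z,w).
$$
Therefore, by \eqref{eq:growth},
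$$
|(R+s)e(z)|\leq C\int_\B\Lambda(z,w)^{m-\kappa}\,\varrho(w)^{-\frac12}\,
\|g(w)\|_w\,d\lambda(w).
$$
Lemma \ref{geometry} (iv), applied with $s+1$ in place of $s$, gives
$\|(R+s)e\|_{s+1}\leq C\|g\|$. The left side equals
$\sqrt s\,\|(R+s)^{1/2}e\|_s$.
\end{proof}

We can now write down the representation formula. Let $\psi(y)=1/y$ for $y>0$ and
$\psi(0)=0$, and put $\phi(x,y)=\chi_{\{0\}}(x)\psi(y)$. On
$\{0\}\times(0,\infty)$ this is the divided difference of $\chi_{(0,\infty)}$.

\begin{prop}\label{representation}
The operator $\psi(D)$ is bounded, and
$$
[P,S_j]^*=T^D_\phi\big([S_j^*,D]\big)=Q(R+s)^{-\frac12}\,G_jU^*\psi(D)\,.
$$
\end{prop}

\begin{proof}
By Lemma \ref{gap}, $\psi(D)$ is bounded, $D\psi(D)=P$ and $QU=0$. Hence
$$
T^D_\phi\big([S_j^*,D]\big)=Q[S_j^*,D]\psi(D)=QS_j^*UU^*\psi(D).
$$
The right side equals $QS_j^*P=[P,S_j]^*$. On the other hand,
$QS_j^*U=Q(R+s)^{-1/2}G_j$ by Lemma \ref{simple}.
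\end{proof}

\begin{proof}[Proof of Theorem \ref{general} (i)]
Combine Lemma \ref{gap}, Proposition \ref{representation} and Lemma \ref{cwikel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general} (ii)]
Let $\Pi=P+Q$ be the Bergman projection. Then
$$
[Q,M_{z_j}]=QM_{z_j}(1-\Pi)-X_j.
$$
For $h\in\Hc_s^r$ we have
$\|(1-\Pi)\bar z_jh\|^2=\langle[S_j^*,S_j]h,h\rangle\leq\|(R+s)^{-1/2}h\|_s^2$.
Thus $[Q,M_{z_j}]\in\Lc_{2k,\infty}$ by Lemma \ref{cwikel} and part (i).

Let $\mathbf A=(A_1,\ldots,A_{2d})$ be the operators of multiplication by the real
coordinates. It follows that $[A_l,Q]\in\Lc_{2k,\infty}$. Extend $f$ to a Lipschitz
function on $\mathbb R^{2d}$, and for $t<1$ let $\chi_t$ be multiplication by the
indicator of $t\B$. The operator $\chi_tQ\chi_t$ has a bounded kernel and so belongs
to $\Lc_2$. Since $\sum_l\psi_l(x,y)(x_l-y_l)=f(x)-f(y)$, we obtain
$$
\chi_t[M_f,Q]\chi_t=\sum_{l=1}^{2d}T^{\mathbf A}_{\psi_l}
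\big(\chi_t[A_l,Q]\chi_t\big).
$$
By Theorem \ref{lipdoi}, the right side has quasi-norm at most
$C\|\nabla f\|_\infty$ in $\Lc_{2k,\infty}$. Let $t\to1$ and use the lower
semicontinuity of singular values under weak operator limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general} (iii)]
Let $d-1<s\leq d$, choose $s'\in(d,s+1)$ and put $\theta=(1+s-s')/2$, so that
$0<\theta<\frac12$. The norm $\|h\|_{s'}$ is equivalent to
$\|(R+s)^{(s-s')/2}h\|_s$.

Let $f\in\Nc_s\subset\Nc_{s'}$. We apply Lemmas \ref{gap} and \ref{simple} with the
parameter $s'$ and with $g=U^*\psi(D)f$. They give
$(R+s')^{-1}\partial_jf=\tilde f+e$, where $\tilde f\in\Nc_{s'}$, the function $e$
depends linearly on $f$, and
$$
\|(R+s)^\theta e\|_s\leq C\|(R+s')^{\frac12}e\|_{s'}\leq C\|f\|_s\,.
$$
With adjoints taken in $\Hc_s^r$, it follows that
$$
S_j^*f=\tilde f+e+(s'-s)(R+s')^{-1}S_j^*f.
$$
This identity shows that $\tilde f\in\Hc_s^r$. Hence $\tilde f\in\Nc_s$ and
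$Q\tilde f=0$. So $X_j^*=QS_j^*P$ is the product of $Q(R+s)^{-\theta}$ and a bounded
operator, and Lemma \ref{cwikel} gives $[B_i^*,B_j]\in\Lc_{k/(2\theta),\infty}$. It
remains to let $s'$ decrease to $d$.
\end{proof}

\section{Proof of Theorem \ref{graded} (i) and (iii)}\label{sec:gradedproof}

From now on $N$ is graded, so $P$ and $Q$ commute with $R$. On homogeneous
polynomials of degree $n$ the norm of $\Hc_s$ is $(s)_n^{-1/2}$ times the Fock norm,
which is defined by $\|z^\beta\|_F^2=\beta!$. Consequently the restrictions $P_n$ and
$Q_n$ of $P$ and $Q$ to degree $n$ do not depend on $s$. The rank $h_n$ of $Q_n$ is
eventually a polynomial in $n$ of degree $k-1$.

\begin{proof}[Proof of Theorem \ref{graded} (i)]
By \eqref{eq:adjoint}, the norm in $\Hc_s^r$ of the restriction of $X_j^*$ to degree
$n+1$ equals $(n+s)^{-1/2}\|Q_n\partial_jP_{n+1}\|_F$, where the last factor is the
operator norm with respect to the Fock norms. Proposition \ref{representation} with
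$s=d+1$ therefore gives
\begin{equation}\label{eq:fock}
\sup_n\|Q_n\partial_jP_{n+1}\|_F<\infty.
\end{equation}
Read for an arbitrary $s>0$, the same equality proves the first assertion and shows
that $(R+s)^{1/2}X_j^*$ is bounded. Lemma \ref{cwikel} then gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graded} (iii)]
In degree $n\geq1$ we have $\sum_jB_jB_j^*=\frac n{n+s-1}Q_n$, and in degree zero
this sum vanishes. Also $\Tr(B_j^*B_jQ_n)=\Tr(B_jB_j^*Q_{n+1})$. Summing over the
degrees, we find
$$
\Tr\Big((Q_0+\cdots+Q_n)\sum_j[B_j^*,B_j]\Big)=\frac{n+1}{n+s}\,h_{n+1}\geq cn^{k-1}.
$$
The projection on the left has rank $O(n^k)$. If $\sum_j[B_j^*,B_j]$ belonged to
$(\Lc_{k,\infty})_0$ with $k>1$, the left side would be $o(n^{k-1})$.
\end{proof}

\section{Proof of Theorem \ref{graded} (ii)}\label{sec:asymp}

In this section $N$ is a homogeneous radical ideal and all norms are Fock norms. We
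compute at regular points only. The a priori bound \eqref{eq:fock} guarantees that
the singular points do not contribute.

Put $\ell(z)=\langle z,v\rangle$. By \eqref{eq:adjoint} and \eqref{eq:algebra}, the
restriction of $[B_v^*,B_v]$ to the range of $Q_n$, $n\geq1$, is $(n+s)^{-1}C_n$,
where
$$
C_n=Q_n\Big(|v|^2-\frac{\ell\,\partial_v}{n+s-1}-\partial_vP_{n+1}\ell\Big)Q_n\,.
$$
These operators are self-adjoint, and they are uniformly bounded by
Theorem \ref{graded} (i). For a unit vector $w$ let
$e_w=\langle z,w\rangle^n/\sqrt{n!}$. Then $\|e_w\|=1$ and
$\langle f,e_w\rangle=\sqrt{n!}\,f(w)$ for $f$ homogeneous of degree $n$. In
particular, $Q_ne_w=e_w$ when $w\in Z$.

\begin{lem}\label{quasimode}
If the unit vector $w$ is a regular point of $Z$, then
$\|(C_n-|\pi_wv|^2)e_w\|\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
Let $x=\langle z,w\rangle$ and let $y$ be orthonormal coordinates on $w^\perp$. For
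fixed $\beta$,
\begin{equation}\label{eq:small}
\|y^\beta x^{n-|\beta|}\|=O(n^{-|\beta|/2})\sqrt{n!}\,.
\end{equation}
This gives $n^{-1}\ell\,\partial_ve_w=|\langle v,w\rangle|^2e_w+O(n^{-1/2})$.

Write $v=v'+v''$ with $v'\in T_wZ$ and $v''\perp T_wZ$. Since $w\in T_wZ$, we have
$v''\perp w$. For $f\in N$ we have $\partial_{v'}f(w)=0$, and therefore
$P_{n+1}(\langle z,v'\rangle e_w)=0$. Since $N$ is radical and $w$ is regular, the
differentials at $w$ of homogeneous elements of $N$ span the annihilator of $T_wZ$.
Multiplying by powers of $x$ to equalize degrees, we find a homogeneous $p\in N$, of
degree $a$ say, such that
$$
p=x^{a-1}\langle z,v''\rangle+\sum_{|\beta|\geq2}c_\beta\,y^\beta x^{a-|\beta|}.
$$
By \eqref{eq:small}, the element $f_n=p\,x^{n+1-a}/\sqrt{n!}$ of $N$ differs from
$\langle z,v''\rangle e_w$ by $O(n^{-1/2})$. Thus
$P_{n+1}(\ell e_w)=f_n+O(n^{-1/2})$. Using first \eqref{eq:fock} and then
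\eqref{eq:small}, we obtain
$$
Q_n\partial_vP_{n+1}(\ell e_w)
=Q_n\frac{(\partial_vp)\,x^{n+1-a}}{\sqrt{n!}}+O(n^{-\frac12})
=|v''|^2e_w+O(n^{-\frac12}).
$$
Finally, $|v|^2-|\langle v,w\rangle|^2-|v''|^2=|\pi_wv|^2$.
\end{proof}

The following is a standard Szeg\H o type argument.

\begin{lem}\label{szego}
The operators $\Pi_n=h_n\int_Y\langle\,\cdot\,,e_w\rangle e_w\,d\sigma(w)$ satisfy
$\|\Pi_n-Q_n\|_1=o(h_n)$.
\end{lem}

\begin{proof}
Since $N$ is radical, $h_n\sim n^{k-1}\deg Y/(k-1)!$. In the Fubini--Study metric
with $\cos\operatorname{dist}(w,w')=|\langle w,w'\rangle|$, the volume of $Y$ is
$\pi^{k-1}\deg Y/(k-1)!$. By Laplace's method,
$$
h_n\int_Y|\langle w,w'\rangle|^{2n}\,d\sigma(w')\to1
$$
at every regular point $w$ of $Y$. The left side is bounded uniformly in $w$ and $n$,
because the part of $Y$ in a ball of radius $t$ has volume $O(t^{2k-2})$. By
dominated convergence, $\Tr\Pi_n^2\sim h_n$. Since $\Pi_n=Q_n\Pi_nQ_n$ and
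$\Tr\Pi_n=h_n$, we get $\|\Pi_n-Q_n\|_2^2=o(h_n)$. As $\Pi_n-Q_n$ has rank at most
$h_n$, the assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graded} (ii)]
Let $\varphi$ be a polynomial and regard $C_n$ as an operator on the range of $Q_n$.
By Lemmas \ref{quasimode} and \ref{szego} and the uniform bound on $C_n$,
$$
\frac{\Tr\varphi(C_n)}{h_n}=\int_Y\langle\varphi(C_n)e_w,e_w\rangle\,d\sigma(w)+o(1)
\to\int_Y\varphi(|\pi_wv|^2)\,d\sigma(w).
$$
Thus the normalized distribution of the singular values of $C_n$ converges weakly to
the distribution of $|\pi_wv|^2$, and all these measures are supported in a fixed
interval.

Let $\mathfrak n(t)$ be the number of singular values of $[B_v^*,B_v]$ that exceed
$t$. Up to a bounded error, it is the sum over $n\geq1$ of the number of singular
values of $C_n$ that exceed $t(n+s)$. We write this sum as an integral in the
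variable $\xi=tn$. The integrand converges for all but countably many $\xi$, so
dominated convergence gives
\begin{align*}
\lim_{t\to0}t^k\,\mathfrak n(t)
&=\frac{\deg Y}{(k-1)!}\int_0^\infty\xi^{k-1}\,
\sigma\big(\{w:|\pi_wv|^2>\xi\}\big)\,d\xi\\
&=\frac{\deg Y}{k!}\int_Y|\pi_wv|^{2k}\,d\sigma(w).
\end{align*}
This is equivalent to the claimed asymptotics of $\mu(t,[B_v^*,B_v])$.
\end{proof}

\end{document}
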